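\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dup}{dup}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

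\title[Orlik's conjecture]{Cyclic covers, Reidemeister torsion \\ and Orlik's conjecture on the integral monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Orlik's conjecture from 1972 on the integral monodromy: the Milnor lattice of any isolated quasihomogeneous hypersurface singularity is a direct sum of cyclic $\Z[t]$-modules whose annihilators form a chain. There is no restriction on the weights, the degree or the number of variables. The decomposition is first obtained at each prime, from the chain complexes of prime power cyclic covers. The local decompositions are glued by Reidemeister torsions, which we control through a structure theorem for the singularities whose monodromy misses an eigenvalue. As an application, we determine the unipotent Jordan blocks of the monodromy in positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

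\subsection{The Milnor lattice}
Let $f\in\C[x_1,\dots,x_n]$ be quasihomogeneous of degree one with respect to rational weights $q_1,\dots,q_n\in(0,1)$, with an isolated critical point at the origin. The {\it Milnor lattice} $M=\widetilde H_{n-1}(f^{-1}(1),\Z)$ is a $\Z[t]$-module, where $t$ acts by the monodromy $x_j\mapsto \exp(2\pi i q_j)x_j$. Let $\nu(m)$ be the multiplicity of the cyclotomic polynomial $\Phi_m$ in the characteristic polynomial of $t$, and set
$$P_c=\prod_{\nu(m)\geq c}\Phi_m\qquad (c\geq 1).$$
These are the invariant factors of $M\otimes\Q$. Milnor--Orlik \cite{MO} computed them from the weights, and Orlik \cite[Conjecture 3.1]{Or} conjectured that they describe $M$ over $\Z$.

Orlik--Randell \cite{OR} studied the monodromy of singularities of chain type, and Cooper \cite{Co} that of singularities of cycle type. Hertling--Mase \cite{HM1,HM2} proved the conjecture for these two types and showed that it is stable under Thom--Sebastiani sums. This covers all invertible polynomials. Their proofs start from explicit models of the lattice, which rely on $f$ having exactly $n$ monomials. We prove the conjecture in general.

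\begin{theorem}\label{main}
For every isolated quasihomogeneous singularity, there is an isomorphism of $\Z[t]$-modules
$$M\cong\bigoplus_{c\geq 1}\Z[t]/(P_c).$$
\end{theorem}

\subsection{Jordan blocks and Massey products}
The Milnor fiber is homotopy equivalent to the infinite cyclic cover of $\C^n\setminus f^{-1}(0)$ defined by $f$. Liu--Maxim--Wang \cite[Theorem 1.1]{LMW} showed that, over any field, the largest unipotent Jordan block in the homology of an infinite cyclic cover determines the length of the longest nonzero Massey product $\langle\eta,\dots,\eta,\omega\rangle$, where $\eta$ is the class of the cover. In our situation these blocks can now be read off from the weights.

\begin{cor}\label{cor}
For a prime $p$, the sizes of the Jordan blocks of $t$ on $M\otimes\F_p$ for the eigenvalue $1$ are the nonzero numbers among
$\sum_{j\geq 0,\ \nu(p^j)\geq c}\varphi(p^j)$, $c\geq 1$.
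\end{cor}

Theorem \ref{main} also implies Orlik's weaker conjecture on the homology of the link \cite[Conjecture 3.2]{Or}, see \cite[Section 13]{HM1}.

\subsection{Prime power covers and gluing}
Our local argument resembles the method of \cite{LMW}, which builds on Papadima--Suciu \cite{PS}. There the chains of a $p^j$-fold cyclic cover are treated as a free complex over the local ring $\F_p[t]/(t-1)^{p^j}$, and Jordan blocks are found by splitting complexes into elementary pieces. In Section \ref{sec2} we split free complexes over $\Z_{(p)}$, for the covers lying between consecutive fixed loci of the monodromy. It gives the conjecture at each prime. For $p$-groups and field coefficients, the same mechanism appears in Yal\c{c}\i n's work on equivariant Moore spaces \cite{Ya}.

What remains is an obstruction in a class group. It is governed by the Reidemeister torsions of the fixed loci, taken at characters which do not occur in their homology. In Section \ref{sec3} we determine how a character can be missing. In Section \ref{sec4} we deduce that the torsions are square roots of explicit products of cyclotomic numbers. These square roots have to be chosen coherently, and the identity $(1-x)(1+x)=1-x^2$ makes this delicate when the order of the monodromy is divisible by $4$. This difficulty is resolved in Section \ref{sec5}, and the proof is completed in Section \ref{sec6}.

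\section{Fixed loci and prime power covers}\label{sec2}

If some $q_i\geq 1/2$, then $f$ contains a quadratic monomial, and a nondegenerate quadratic form can be split off by a graded change of coordinates. Splitting off a square replaces $t$ by $-t$ \cite{ST}, which does not affect Theorem \ref{main}. So we assume from now on that $q_i<1/2$ for all $i\in I=\{1,\dots,n\}$.

Write $q_i=v_i/u_i$ in lowest terms, let $d=\lcm(u_i)$, and let $G=\langle t\rangle$ be the cyclic group of order $d$. We identify indices with variables. A subset $J\subset I$ is {\it admissible} if $(q_i)_{i\in J}$ are the weights of an isolated singularity. The restriction of an isolated singularity to the fixed space of a subgroup of $G$ is again isolated. In particular, $I_e=\{i: u_i\mid e\}$ is admissible for $e\mid d$. Set $n_e=|I_e|$ and $r_e=\lfloor n_e/2\rfloor$.

Let $\Lambda_e$ be the class of the $G$-orbit of size $e$ in the Burnside ring, which we also view as a permutation representation. Thus $\Lambda_e\Lambda_{e'}=\gcd(e,e')\Lambda_{\lcm(e,e')}$. Set
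$$X(J)=\prod_{i\in J}\big(1-\Lambda_{u_i}/v_i\big).$$
For admissible $J$, this class has integer coefficients, and $(-1)^{|J|}X(J)$ is the monodromy representation \cite{MO}. We write $\chi(X,m)$ for the multiplicity in $X$ of a character of order $m$, and abbreviate $\chi(J,m)=\chi(X(J),m)$ and $\chi(e,m)=\chi(I_e,m)$.

\begin{defn}
A {\it pair} is $(e,m)$ with $m\mid e\mid d$. It is {\it null} if $\chi(e,m)=0$. An {\it edge} joins two divisors $m\mid m^*$ of $d$ whose ratio is a power $p^j>1$ of a prime. Given such an edge and a multiple $e$ of $m^*$, we denote by $e^-$ the largest divisor of $e$ with $\ord_p e^-<\ord_p m^*$.

A {\it system} is a family of abelian groups $A_m$, $m\mid d$, with compatible restriction maps $a\mapsto a|_m$ to divisors. It is {\it elementary} if, for some $s$, it is constant on the multiples of $s$ and zero elsewhere. A function $\alpha(e,m)\in A_m$ is {\it additive} if there are $a_{e'}\in A_{e'}$ with $\alpha(e,m)=\sum_{m\mid e'\mid e}a_{e'}|_m$.
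\end{defn}

An additive function satisfies, for every edge,
\begin{equation}\label{add}
\alpha(e,m)=\alpha(e,m^*)|_m+\alpha(e^-,m).
\end{equation}
For example, $\chi(e,m)$ is additive. Hence $\chi(e,m)=\chi(e,m^*)$ if and only if $(e^-,m)$ is null. Let $\zeta_m$ be the class of $t$ in $\Q[t]/(\Phi_m)$.

\begin{lm}\label{ext}
Consider a direct sum of elementary systems, or the system $\langle-1,\zeta_m\rangle/\{\pm1\}$ with restrictions $\zeta_{m^*}\mapsto\zeta_m$. A function on the null pairs which satisfies \eqref{add} whenever all three pairs are null extends to an additive function.
\end{lm}

\begin{proof}
We construct $a_e$ by induction on $e$. After subtracting the contributions of the proper divisors of $e$, we are left with a family $\alpha(m)$, indexed by $N=\{m:(e,m)\text{ is null}\}$, which is compatible along edges. We must lift it to $A_e$.

By \eqref{add}, the differences $\chi(e,m_0p^i)-\chi(e,m_0p^j)$, for fixed $i<j$ and varying $m_0$ prime to $p$, are all $\geq0$ or all $\leq0$. So the exponents of each prime can be totally ordered in such a way that $|\chi(e,\cdot)|$ is increasing in each exponent, cf. \cite[Theorem 12.1]{HM1}. Then $N$ is a lower set in a product of chains. It follows that the multiples of $s$ in $N$ form a connected graph, which settles the elementary case. For the second system we treat each $p$-primary part separately. It is constant along the edges belonging to other primes, and these edges join every element of $N$ to one of the form $m_0p^i$, with $m_0$ fixed. So it suffices to lift $\alpha(m_0p^i)$ for the largest such $i$.
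\end{proof}

Let $Z$ be the part of the unit sphere where $\operatorname{Re}f\geq0$. It is a compact smooth $G$-manifold, and its interior is equivariantly diffeomorphic to $f^{-1}(1)\times\R$. Fix a smooth equivariant triangulation \cite{Il} in which stabilizers fix their simplices pointwise, and choose an oriented simplex in each orbit. Let $C(e)$ be the augmented chain complex of the fixed set of $t^e$, shifted up by one degree. It is spanned by the orbits of size dividing $e$. Its only homology is the Milnor lattice $M(e)$ of $f|_{\C^{I_e}}$, in degree $n_e$ \cite{Mi}. The chosen simplices give a basis of $C(e)\otimes_{\Z[G]}\Q(\zeta_m)$, and hence, up to sign, a generator
$$\omega(e,m)\in\det\big(M(e)\otimes_{\Z[G]}\Q(\zeta_m)\big)^{(-1)^{n_e}}.$$
For a null pair, this is a number $\tau(e,m)\in\Q(\zeta_m)^*$, the {\it Reidemeister torsion}. We write $\doteq$ for equality up to a factor in $\Q^*$. For a polynomial $P$, let $P^*(\zeta)$ be the first nonzero coefficient of the power series $P(\zeta\exp x)$. This is multiplicative in $P$, and $(t^e-1)^*(\zeta_m)=e$ if $m\mid e$.

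Fix a prime $p$ and divisors $m_0\mid e_0\mid d$ prime to $p$, and set $e_j=e_0p^j$. The divisors $m_0p^i$ of $d$ form a {\it $p$-line}. The ring $R_j=\Z_{(p)}[t]/(\Phi_{m_0}(t^{p^j}))$ is a connected semilocal direct factor of $\Z_{(p)}[t]/(t^{e_j}-1)$. A {\it local unit} is a quotient of polynomials which are invertible in $R_0$, hence in every $R_j$. For example, $\Phi_s$ is a local unit if $s$ is not of the form $m_0p^i$.

\begin{prop}\label{local}
The module $M_j=M(e_j)\otimes_{\Z[t]}R_j$ is a direct sum of cyclic modules $R_jx\cong R_j/(P)$, where the polynomials $P$ divide $t^{e_j}-1$ and form a chain under divisibility. For $m$ on the line, set
$$\xi(e_j,m)=\bigwedge x\quad\text{if $n_{e_j}$ is even},\qquad \xi(e_j,m)=\Big(\bigwedge P^*(\zeta_m)x\Big)^{-1}\quad\text{if $n_{e_j}$ is odd},$$
where the products run over the summands with $P(\zeta_m)=0$. The decompositions can be chosen with the following property. For $e=e_j$ and $m^*\mid e$ on the line, there is a local unit $u$ such that, for all $m\mid m^*$ on the line,
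\begin{equation}\label{loc}
\frac{\omega(e,m)}{\xi(e,m)}\doteq u(\zeta_m)\,\frac{\omega(e^-,m)}{\xi(e^-,m)}\prod_{s}\Phi_s^*(\zeta_m)^{(r_e-r_{e^-})\chi(e^-,s)} .
\end{equation}
Here $s$ runs over the proper divisors of $m^*$ on the line, and the fraction on the right is read as $1$ for $m=m^*$.
\end{prop}

\begin{proof}
We use induction on $j$, starting from the zero complex for $j=-1$. If $I_{e_j}=I_{e_{j-1}}$, nothing changes. Otherwise, $K=(C(e_j)/C(e_{j-1}))\otimes R_j$ is a bounded complex of based free $R_j$-modules, and its homology has no $p$-torsion. By the Auslander--Buchsbaum formula, an $R_j$-module of finite projective dimension without $p$-torsion is projective, hence free. So $M_j$ is free if $M_{j-1}=0$. In general, after a homotopy equivalence, $K$ fits into an exact sequence
$$0\to M_j\to K_{n_{e_j}}\to\cdots\to K_{n_{e_{j-1}}+1}\to M_{j-1}\to0 .$$
For a nonzero summand $R_j/(P)$ of $M_{j-1}$, set $P'=(t^{e_j}-1)/P$. Both $P$ and $P'$ lie in the radical of $R_j$, so the periodic resolution with differentials $P,P',P,\dots$ is minimal. Our sequence is therefore the direct sum of the truncated periodic resolutions, of contractible complexes, and of a free summand of $M_j$. Thus $M_j$ consists of a free module and of either all the $R_j/(P)$ or all the $R_j/(P')$. This proves the first assertion.

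The basis of $\det K$ given by this decomposition differs from the simplicial one by a unit of $R_j$. Break the resolutions into sequences
$$0\to R_j/(Q')\xrightarrow{\,Q\,}R_j\to R_j/(Q)\to0,\qquad \{Q,Q'\}=\{P,P'\},$$
with generators $x',b,x$ in degrees $i+1,i+1,i$. At $\zeta=\zeta_m$, we have $b\mapsto x$ if $Q(\zeta)=0$, and $x'=Q(\zeta)b$ otherwise. Moreover $Q^*(\zeta)Q'^*(\zeta)\doteq1$. In both cases, the factor of $\xi$ belonging to $x'$ is, up to $\Q^*$, the factor belonging to $x$ multiplied by $b^{-1}$ for even $i$, and by $Q^*(\zeta)b$ for odd $i$. There are $r_{e_j}-r_{e_{j-1}}$ odd values of $i$. For each of them, the product of the $Q^*(\zeta)$ over all summands is $\prod_s\Phi_s^*(\zeta)^{-\chi(e_{j-1},s)}$, up to $\Q^*$ and a local unit. This proves \eqref{loc} when $e^-=e_{j-1}$.

The general case follows by multiplying these formulas. Indeed, the products $\prod_s\Phi_s^{\chi(e_j,s)}$ and $\prod_s\Phi_s^{\chi(e_{j-1},s)}$, taken over the line, differ by a local unit and a power of $t^{e_j}-1$.
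\end{proof}

In particular, $M\otimes\Z_p$ has a {\it standard basis} $x_{p,1},x_{p,2},\dots$ for each $p$, that is, generators of a decomposition $\bigoplus_c\Z_p[t]/(P_c)$. Set $T_c=\{m:\nu(m)=c\}$. The next criterion combines the theory of genera of lattices \cite{Ja} with Swan's argument for cyclic groups \cite{Sw}.

\begin{lm}\label{glue}
Suppose that there are generators $\eta_m$ of $\det(M\otimes_{\Z[G]}\Q(\zeta_m))$ with the following property: for each prime $p$ and each $c\geq1$, there is $u\in\Z_p[G]^*$ with
$$\eta_m\doteq u(\zeta_m)\,x_{p,1}\wedge\dots\wedge x_{p,c}\qquad\text{for all }m\in T_c .$$
Then Theorem \ref{main} holds for $M$.
\end{lm}

\begin{proof}
The rational factors form a finite id\`ele of $\Q$ for each $m$. We claim that any family of such id\`eles lies in $\Q[G]^*\cdot\prod_p\Z_p[G]^*$. We may assume that its members lie in $\widehat\Z^*$. By M\"obius inversion, we may further assume that they equal some $a$ for $m\mid e$, and $1$ otherwise. Choose a positive integer $k\equiv a \bmod d^2$. The polynomial $(1-t^{ek})/(1-t^e)$ is a unit of $\Z_p[G]$ for $p\mid d$. Its value at $\zeta_m$ is $k$ if $m\mid e$, and a unit of $\Z[\zeta_m]$ otherwise. Multiplying our family by these latter units moves it into $\prod_p\Z_p[G]^*$, as claimed.

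After changing the $\eta_m$, we may thus replace $\doteq$ by equality. Rescaling $x_{p,c}$ by $u$ and $x_{p,c+1}$ by $u^{-1}$, we may also assume $u=1$. Identify $M\otimes\Q$ with $M'\otimes\Q$, where $M'=\bigoplus_c\Z[t]/(P_c)$, so that the $\eta_m$ become the standard volume elements. Then $M\otimes\Z_p=g_p(M'\otimes\Z_p)$, where $g_p$ is a $\Q_p$-point of $\prod_m\mathrm{SL}_{\nu(m)}(\Q(\zeta_m))$, and we can take $g_p=1$ for almost all $p$. By strong approximation, a rational point of this group carries $M'$ to $M$.
\end{proof}

\section{Missing eigenvalues}\label{sec3}

In this section, $J$ is admissible and $G_J$ is the image of $G$ in $(\C^*)^J$. We fix a character $\psi$ of $G_J$, of order $m$, with $\chi(J,m)=0$. All monomials are in the variables of $J$. The {\it height} of an integer is $\hgt=\ord_2$, and the height of a variable $i$ is $\hgt(u_i)$.

\begin{theorem}\label{structure}
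There is a nonempty family $\sB$ of disjoint subsets of $J$, called blocks, with the following properties.
\begin{enumerate}[(1)]
\item The variables of a block $B$ have a common denominator $u_B$, and $B$ is open or closed. An open block is a variable $y$ with a partner $z$, such that $y^az$ has degree one and $u_y=au_z$ for some $a$; we set $\bar u_B=u_z$. A closed block has odd cardinality and satisfies $X(B)=1-\Lambda_{u_B}$; we set $\bar u_B=1$. The partners are distinct and lie outside the blocks.
\item For a set $A$ of open blocks, let $J[A]$ be obtained by deleting these blocks and their partners. Then $J[A]$ is admissible and $\chi(J[A],m)=0$.
\item For each $B\in\sB$ there is a subgroup $K_B\subset\ker\psi$ which moves only the variables of $B$, and one of the following holds.
\begin{enumerate}[\rm(I)]
\item $|\sB|=1$ and $|K_B|=u_B/\bar u_B$.
\item $|\sB|\geq2$ and $|K_B|=u_B/2\bar u_B$. For some $k\geq1$, the variables outside the blocks have height $<k$, every $\bar u_B$ has height $k-1$, and at most one block has height $>k$. Moreover, $\hgt(m)=k$ if $|\sB|$ is even, and $\hgt(m)<k$ if $|\sB|$ is odd.
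\end{enumerate}
\end{enumerate}
\end{theorem}

Since $G_J$ is cyclic, (3) implies that, for each prime $p$ dividing $|K_B|$,
\begin{equation}\label{private}
\ord_p(u_B/|K_B|)\geq\ord_p m\quad\text{and}\quad\ord_p(u_B/|K_B|)\geq\ord_pu_i\ \text{ for }i\in J\setminus B.
\end{equation}

A {\it frame} is a set $E$ of monomials of degree one, with linearly independent exponents, which involves exactly $|E|$ variables. It is {\it full} if $|E|=|J|$. Let $D_E$ be the finite group of diagonal maps in these variables which fix the monomials of $E$, and let $G_E\subset D_E$ be the image of $G_J$. Any set $B$ of these variables meets at least $|B|$ monomials of $E$. By submodularity, the sets for which equality holds are closed under union and intersection. The minimal nonempty ones are the {\it sources} of $E$. Distinct sources are disjoint and meet disjoint sets of monomials. For a source $B$, let $H_B\subset D_E$ be the subgroup moving only $B$.

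Given a full frame $S$, a set of variables is {\it paired} if it is a disjoint union of two-element sets, each the support of a monomial of $S$. A source is {\it neutral} if it is paired and its monomials involve no other variables. The decomposition used in the next proof is a form of the nonnegative formulas of Stapledon \cite{Sta} and Larson--Payne--Stapledon \cite{LPS}, see also \cite{ELT}.

\begin{lm}\label{pos}
Let $S$ be a full frame, and let $E\subset S$ be a frame whose missing variables are paired. Then every character of $D_E$ which pulls back to $\psi$ is trivial on $H_B$ for some non-neutral source $B$.
\end{lm}

\begin{proof}
Take a generic combination of the monomials of degree one and of the $x_i^N$, with $N$ a large multiple of $d$. The terms $x_i^N$ do not change the Milnor number on any fixed subspace. Lifting $S$ to level zero and the other monomials to generic positive levels, we get a triangulation of the Newton boundary in which $S$ is a simplex. Let $E'$ run over the simplices, including the empty one, which involve exactly $|E'|$ variables. Then, as virtual representations of $G_J$,
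$$(-1)^{|J|}X(J)=\sum_{E'}(-1)^{|J|-|E'|}\,\C[D_{E'}].$$
Indeed, the equality of the traces of a group element is Kouchnirenko's formula \cite{Ko} for the Milnor number on its fixed subspace.

A character of $D_{E'}$ is given by a lattice point which is a combination of the vertices of $E'$ with coefficients in $[0,1)$. It factors through $D_{E''}$, for $E''\subset E'$, if and only if the coefficients vanish outside $E''$. So there is a unique smallest such $E''$. It equals $E'$ exactly when the character is {\it new}, that is, nontrivial on $H_B$ for every source $B$ of $E'$. Hence the right side above is the sum of the new characters of all the $D_{E'}$, with multiplicities
$$\ell(E')=\sum_{E''\supset E'}(-1)^{|J|-|E''|}.$$
The link of $E'$ projects to a simplicial fan subdividing the orthant of the missing variables, and $\ell(E')$ is the sum of its local $h$-vector. By Stanley \cite[Theorem 4.6]{St}, this is the dimension of the ideal generated by the interior faces in the face ring modulo the linear functions. In particular, $\ell(E')\geq0$.

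We claim that $\ell(E)>0$. Let the missing variables form $r$ pairs. Their monomials span an interior cone $\sigma$ of the fan. In the plane of each pair, the ray of the monomial and the two coordinate rays carry nonzero weights satisfying the balancing condition. The product of these tripods is a balanced $r$-dimensional fan, and $\sigma$ is its only cone not contained in the boundary of the orthant. Subdivide it simplicially, without subdividing $\sigma$, so that each cone lies in a cone of the link. View face rings as rings of piecewise polynomial functions. The face monomial of $\sigma$ vanishes on the boundary of the orthant, so it restricts to the face monomial of $\sigma$ on the new fan. A balanced weight defines a linear form on the degree $r$ part of the face ring modulo linear functions, which is nonzero on the cones of nonzero weight \cite{FS}. This proves the claim.

So no new character of $D_E$ pulls back to $\psi$. A character violating the lemma would become new after deleting the neutral sources on which it is trivial, and the missing variables would still be paired.
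\end{proof}

Call a source $B$ of $E$ {\it trivial} if it is not neutral, $H_B\subset G_E$, and $\psi$ is trivial on $H_B$. The next lemma is a variant of Brieskorn's graph criterion \cite{Br}.

\begin{lm}\label{bri}
In Lemma \ref{pos}, assume that $\psi$ factors through $G_E$. Then $E$ has a trivial source, or else it is {\rm exceptional}: there are a family $\sB$ of at least two non-neutral sources and an element $\iota\in G_E\cap\prod_{B\in\sB}H_B$ such that
\begin{enumerate}[(1)]
\item for $B\in\sB$, the group $H_B$ is cyclic of even order, its subgroup of squares lies in $\ker\psi\subset G_E$, and the $B$-component of $\iota$ generates its Sylow $2$-subgroup;
\item $\iota^2$ moves at most one source, and $\psi(\iota)=(-1)^{|\sB|-1}$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $B$ run over the non-neutral sources, let $C=G_E\cap\prod H_B$, and let $C_B$ be the projection of $C$ to $H_B$. The character groups $\widehat C_B$ generate the cyclic group $\widehat C$, which we write additively. If $C_B\neq H_B$, then every character of $C_B$ has a nontrivial extension to $H_B$. So by Lemma \ref{pos}, in every decomposition $\psi|_C=\sum\psi_B$ with $\psi_B\in\widehat C_B$, we have $\psi_B=0$ for some $B$ with $C_B=H_B$.

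If an odd prime $p$ divides at least two of the $|C_B|$, then the $p$-components of the corresponding $\psi_B$ can all be chosen nonzero. Make such choices. Let $\sB$ consist of those $B$ with $C_B=H_B$ for which the odd part of $\psi_B$ still vanishes. Then $\sB\neq\emptyset$, and for $B\in\sB$ the odd part of $H_B$ lies in $C\cap\ker\psi$. If there is no trivial source, these $H_B$ have even order.

No $C_B$ with $B\notin\sB$ has even order. Otherwise we could add the element of order two to every vanishing summand from $\sB$, and compensate in $\psi_B$. Likewise, if two of the $|H_B|$, $B\in\sB$, were divisible by $4$, then all their $2$-components could be chosen nonzero. So all but one of the $2$-parts have a unique nonzero element, namely the element of order two. The $2$-part of $\psi|_C$ must then be $|\sB|-1$ times this element. If $|\sB|=1$, we get a trivial source. Otherwise, let $\iota$ generate the Sylow $2$-subgroup of $C$.
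\end{proof}

We will use the following criterion \cite[Theorem 1]{KS}, \cite[Theorem 2.2]{HK}. A set $J$ is admissible if and only if every nonempty $L\subset J$ either supports a monomial of degree one, or has at least $|L|$ {\it pointers}. A pointer is a variable in $J\setminus L$ whose product with some monomial in $L$ has degree one.

Applying this to $L=\{i\}$, we find monomials $f_i=x_i^{a_i}x_{\kappa(i)}$ or $f_i=x_i^{a_i}$ of degree one. Here $a_i\geq2$, and $a_i\geq 3$ in the second case. We call $i$ a {\it child} of $\kappa(i)$ in the first case, and a {\it root} in the second. A {\it leaf} is a variable without children. The $f_i$ form a full frame $S$. Its sources are the leaves and those cycles of $\kappa$ which have no further children, and the neutral sources are the even cycles among them. For a leaf $i$, the group $H_B$ is cyclic of order $a_i$. For a cycle it is cyclic and nontrivial, it acts faithfully on each variable, and it has order $1+\prod a_i$ if the cycle is odd.

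Assume that $S$ has no trivial source, and let $\sB,\iota$ be as in Lemma \ref{bri}. For a leaf $y\in\sB$, set $Y=y^{a_y/2}$, so that $\deg Y>1/4$. A monomial of degree one is fixed by $G_J$, hence by the squares in $H_B$ and by $\iota$. So it involves a leaf of $\sB$ through a power $Y^{n_B}$, it involves a cycle of $\sB$ through a factor of degree $n_B/2$, and the integers $n_B$ have even sum. For degree reasons, $\sum n_B\in\{0,2\}$. Call the monomial {\it mixed} if two of the $n_B$ equal $1$.

\begin{lm}\label{mixed}
Every mixed monomial $\mu$ is a product of two monomials of degree $1/2$.
\end{lm}

\begin{proof}
Suppose not. Then the two members of $\sB$ occurring in $\mu$ are leaves $y,y'$ which are not roots. We may assume that $\kappa(y)\neq\kappa(y')$. Otherwise the criterion for $L=\{y,y'\}$ gives a second variable of the same weight as $\kappa(y)$, and we redirect $y'$ to it. This creates no new sources.

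Write $\mu=\prod x_i^{\mu_i}=\prod f_i^{c_i}$ with $c_i\in\Q$. Then
$$a_ic_i+\sum_{\kappa(j)=i}c_j=\mu_i,\qquad \sum_i c_i=1,\qquad c_y=c_{y'}=\tfrac12 .$$
Let $U_j$ consist of $j$ and all its iterated children. If $U$ is closed under taking children, let $D_U\subset D_S$ be the subgroup moving only $U$. The values of $\mu$ on $D_U$ form the group generated by the $\exp(2\pi ic_j)$, $j\in U$. Call $j$ a {\it junction} if it has at least two children, or if it has one child and $\mu_j>0$.

\smallskip
{\it Step 1: auxiliary frames.} We use two kinds of frames. The first is $S_j=(S\setminus\{f_j\})\cup\{\mu\}$, where $c_j\neq0$ and $j\neq y,y'$. The second is $S\setminus\{f_i:i\in U_z\}$, where $U_z$ is a path of even cardinality starting at $y$ (or, symmetrically, at $y'$).

Neither kind is exceptional. Suppose that $\sB_1,\iota_1$ were as in Lemma \ref{bri} for such a frame. The groups generated by $\iota$ and $\iota_1$ are nested. We cannot have $\iota_1\in\langle\iota^2\rangle$, since $\iota_1$ moves two sources. If $\iota\in\langle\iota_1^2\rangle$, then $\psi(\iota)=1$, so $|\sB|\geq3$. Then $\iota$ moves $y'$ and also a third member of $\sB$, which is still a source, and this is impossible. So the two groups are equal. As $y$ and $y'$ cannot lie in different sources of $S_j$, we get $|\sB_1|=|\sB|-1$ for both kinds. This contradicts the value of $\psi(\iota)$.

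\smallskip
{\it Step 2: junctions. If $j$ is a junction and $c_j\neq0$, then $U_j$ does not contain both $y$ and $y'$, every leaf in $U_j$ occurs in $\mu$, we have $D_{U_j}\cap\ker\mu\subset\ker\psi$, and $c_j\Z$ contains $1$ and all $c_i$, $i\in U_j$.}

By Step 1, $S_j$ has a trivial source $B$. Counting the monomials which meet $B$, we find four possibilities.
\begin{enumerate}[(a)]
\item $B$ is a source of $S$ not meeting $\mu$. This is excluded by assumption.
\item $B$ misses $\mu$ and $j$, and it is $\{\kappa(j)\}$ or a cycle through $\kappa(j)$. Then $H_B$ moves $f_j$, so $H_B\not\subset G_J$.
\item $B$ misses $\mu$, contains $j$, and has exactly one child outside $B$. By minimality $B$ is a path ending at $j$, so $j$ is not a junction.
\item $B=U_j$.
\end{enumerate}
So (d) holds, and minimality gives the assertion on leaves. Since $H_B\subset G_J$, this group fixes $f_j$. Hence it equals $D_{U_j}\cap\ker\mu$, and the $U_j$-part of the exponent of $f_j$ is an integral combination of those of $\mu$ and the other $f_i$. This gives the assertion on $c_j\Z$. Finally, suppose that $y,y'\in U_j$. The product of the two corresponding components of $\iota$ then lies in $\ker\psi$. It must be an odd power of $\iota$, so $|\sB|=2$ and $\psi(\iota)=-1$, a contradiction.

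\smallskip
{\it Step 3: a degree identity.} Let $U=\{i_1=y,i_2,\dots,i_{2r-1}\}$ be the longest sequence in which each term is the only child of the next, and in which $\mu_{i_{2l}}=0$ and $c_{i_{2l+1}}=-c_{i_{2l}}$ for $l<r$. Then $\sum_Uc_i=1/2$. Also $c_{i_{2r-1}}=1/b$ for an even integer $b$, and all $c_i$, $i\in U$, lie in $\frac1b\Z$. The variable $i_{2r-1}$ is not a root, for otherwise the $U$-part of $\mu$ would have degree $1/2$. Set $z=\kappa(i_{2r-1})$, and define $U',b',z'$ in the same way from $y'$. The $U$-part of $\mu$ has degree $1/2-q_z/b$, and $\iota$ acts on it by $-1$. So this degree has an even denominator. Consequently,
\begin{equation}\label{parity}
\text{if $z$ is a root, then $4\mid a_zb$.}
\end{equation}

Define new weights $\hat q_i$ by requiring that $\hat q_z=\hat q_{z'}=0$ and that $f_i$ has degree one for $i\neq z,z'$. For such $i$ we have $0<\hat q_i\leq1/2$, with equality only if $a_i=2$ and $i$ is a child of $z$ or $z'$. Set $W(L)=\sum_{i\in L}\mu_i\hat q_i$ and $\vartheta=1-\hat q_{\kappa(z)}$, with $\vartheta=1$ if $z$ is a root. Define $\vartheta'$ likewise. We have $W(U)=W(U')=1/2$. Computing the new degree of $\mu=\prod f_i^{c_i}$ gives
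\begin{equation}\label{degree}
W\big(J\setminus(U\cup U')\big)+c_z\vartheta+c_{z'}\vartheta'=0,
\end{equation}
where the last term is omitted if $z=z'$.

If $z=z'$, then $c_z=0$ by Step 2. So $\mu$ involves only $U$, $U'$ and $z$, and $\mu_z=1/b+1/b'$. This forces $b=b'=2$ and $\kappa(y)=\kappa(y')$, which we excluded. So $z\neq z'$. If $c_z,c_{z'}\geq0$, then both vanish by \eqref{degree}, and in the same way $\mu_z=1/b$, which is absurd. We may therefore assume that $c_z<0$.

\smallskip
{\it Step 4: if $c_z<0$, there is a set $L$, disjoint from $U\cup U'$, whose surplus $W(L)+c_z\vartheta$ is nonnegative.}

Suppose first that $z$ is a junction. As $c_z<0$, it has a second child. Let $L=U_z\setminus(U\cup\{z\})$ and $\sigma=\sum_Lc_i$. By Step 2, we have $y'\notin U_z$ and $\sigma,\frac12\in c_z\Z$.

If $z$ lies on a cycle, then $\sigma=W(L)-c_z\hat q_{\kappa(z)}>W(L)$, and the surplus is $\sigma+c_z\geq0$. It is nonzero, because the $U_z$-part of $\mu$ has degree $1/2+\sigma+c_z$.

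If $z$ is not on a cycle, then $\sigma=W(L)>0$, and the surplus is at least $\sigma+c_z$. Here $\sigma$ has an odd denominator. Otherwise $\mu$ would take the value $-1$ on a $2$-element of $D_L$. By Step 2, its product with the $y$-component of $\iota$ would lie in $G_J$. This product moves $Y$ and fixes $y'$. But a $2$-element of $G_J$ either lies in $\langle\iota^2\rangle$ or has $\iota$ as a power, so it cannot do both. In particular, $\sigma\neq-c_z$.

So the surplus of a junction is positive. Suppose moreover that $L$ contains a leaf $i$ such that $c_i>0$ has odd denominator $N$. Then $W(L)\geq1/2N$. In both cases above we get $\sigma>1/2N$, and $1/2N\in c_z\Z$. Hence
\begin{equation}\label{surplus}
W(L)+c_z\vartheta\geq1/2N .
\end{equation}

Suppose next that $z$ is not a junction, so that $c_z=-1/a_zb$. Let $E=S\setminus\{f_i:i\in U_z\}$. An element of $D_{U_z}\cap\ker\mu$ fixes the $U$-part of $\mu$. Taking $b$-th powers, we see that it fixes $x_z$, so it lies in $D_U\cap\ker\mu$. This group is contained in $\ker\psi$, by Lemma \ref{bri} if $r=1$, and by Step 2 for $i_{2r-1}$ if $r>1$. Thus $\psi$ factors through $G_E$, and by Step 1 the frame $E$ has a trivial source $L$. A generator of $H_L$ lifts to some $h\in\ker\psi\subset G_J$ which moves only $L\cup U_z$. Since $h$ fixes $\mu$, we get $c_i\in c_z\Z$ for all $i\in L$. There are three cases.

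If $L=\{\kappa(z)\}$, then $c_{\kappa(z)}$ is a positive multiple of $-c_z$, so $\kappa(z)$ occurs in $\mu$. Step 2 then gives $c_{\kappa(z)}=-c_z$, contrary to the maximality of $U$.

If $L$ is a cycle through $\kappa(z)$, then $\sum_Lc_i=W(L)-c_z\hat q_{\kappa(z)}$ is a positive multiple of $-c_z$. As before, the surplus $\sum_Lc_i+c_z$ is positive, since no factor of $\mu$ has degree $1/2$.

Otherwise $L$ is a source of $S$, and we call it a {\it compensator}. The order of $H_L$ is odd. Indeed, $H_L$ cannot contain the image of $\iota$, as this would give $|\sB|=2$ and $\psi(\iota)=1$. So its Sylow $2$-subgroup lies in $\langle\iota^2\rangle$, and it is then trivial by Lemma \ref{bri}(1). Let $N$ be the order of the character $\mu$ on $H_L$. If $N=1$, then $h$ is the product of a generator of $H_L$ and an element of $D_{U_z}\cap\ker\mu$, so $L$ would be a trivial source of $S$. Thus $N>1$ is odd, and $2N\mid a_zb$. We obtain
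$$W(L)\geq1/2N\geq-c_z\vartheta.$$
The second inequality is an equality only if $a_zb=2N$ and $\vartheta=1$. By \eqref{parity}, this requires $\kappa(z)=z'$. The first is an equality only if $L$ is a leaf $i$ with $c_i=1/N$, and $\kappa(i)$ is a child of $z'$ with exponent $2$.

\smallskip
{\it Step 5: conclusion.} If $c_{z'}\geq0$, then \eqref{degree} forces $c_{z'}=0$, zero surplus, and that $\mu$ involves only $U$, $U'$, $L$ and $z'$. So $L$ is a compensator for which both equalities hold. Then $\mu_{z'}=1/b'-1/2N-1/2N$, which is not an integer.

Let $c_{z'}<0$, and let $L'$ be the set given by Step 4 for $z'$. By Step 2, neither of $z,z'$ is an iterated child of the other. So both surpluses are positive, and by \eqref{degree} the sets $L$ and $L'$ must meet. Up to symmetry, this leaves two cases. In the first, $z'$ is a junction and $L$ is a compensator which is a leaf in $L'$. Then \eqref{surplus} and $-c_z\vartheta<1/2N$ contradict \eqref{degree}. In the second, $L=L'$ is a compensator for both, with elements $h,h'$. For a prime $p\mid N$, the $p$-parts of $h$ and $h'$ generate nested groups. So one of these $p$-parts moves only $L$. Then it does not fix $\mu$, a contradiction.
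\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
If $S$ has a trivial source $B$, take $\sB=\{B\}$ and $K_B=H_B$. Otherwise take $\sB$ from Lemma \ref{bri}, and let $K_B$ be the group of squares in $H_B$. Roots and odd cycles are the closed blocks. In both cases, the elements of $G_J$ which move only the blocks project onto each $H_B$. This gives $u_B=|H_B|\,\bar u_B$. In the second case, let $k-1$ be the largest height outside the blocks, with $k=1$ if there are no other variables. Then $\iota$ generates the $2$-part of $\langle t^{2^{k-1}}\rangle$, and (3) follows. For an odd cycle, the formula for $X(B)$ follows from $\prod_B(1/q_i-1)=\prod_Ba_i=u_B-1$.

We now delete open blocks one at a time. Let $J'=J[A]$ be admissible, and let $y$ be a further open block. The criterion for $\{y\}$ gives a monomial $y^{a_y}z$ in $J'$. This allows us to choose the partners distinct. We claim that $J'\setminus\{y,z\}$ is admissible. If not, some subset $L$ supports no monomial of degree one and has fewer than $|L|$ pointers there. So $y$ or $z$ is a pointer of $L$ in $J'$. If $y$ is a pointer, the monomial in question is mixed. By Lemma \ref{mixed}, the square of one of its factors has degree one and is supported in $L$, a contradiction.

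Hence $z$ is a pointer, so $y^{a_y}$ has the degree of a monomial in $L$. Consider any monomial of degree one in $L\cup\{y\}$, possibly with one more linear factor. If it is mixed, replace it by the square of a factor of degree $1/2$ supported in $L\cup\{y\}$. Then substitute the monomial in $L$ for $y^{a_y}$. This shows that $L\cup\{y\}$ supports no monomial of degree one, and that its pointers are pointers of $L$. There are at most $|L|$ of these, contrary to the admissibility of $J'$.

Finally, $u_y=a_yu_z$ implies $v_y=u_z-v_z$, and so
\begin{equation}\label{pair}
X(\{y,z\})=1+(\Lambda_{u_y}-\Lambda_{u_z})/v_z .
\end{equation}
The second term has nonnegative multiplicities. Hence $|\chi(J[A],m)|\leq|\chi(J,m)|=0$.
\end{proof}

\section{Reidemeister torsion and cyclotomic symbols}\label{sec4}

Let $\sF_m$ be the free abelian group on symbols $[b]$, $b\in\Z/m$, and let $\sS_m$ be its quotient by the relations $[b]=[-b]$. Both are systems. For $s\mid m$, let $\val_s\colon\sS_m\to\Z$ send $[b]$ to $1$ if $s\mid b$, and to $0$ otherwise. These maps commute with restriction.

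\begin{lm}\label{split}
The system $\sS$ is a direct sum of elementary systems with group $\Z$, and the map of systems $\sF\to\sS$ has a section. For each $s\mid d$, there is $\mathbf e_s\in\sS_d$ which restricts to zero in $\sS_m$ for $s\nmid m$, and satisfies $\val_s\mathbf e_s=1$ and $\val_{s'}\mathbf e_s=0$ for $s'\neq s$.
\end{lm}

\begin{proof}
The system $\sF$ is the tensor product of its primary parts $\sF^{(p)}$. For odd $p$, expand $b$ with digits of absolute value $<p/2$, and let $b^\flat$ be obtained by erasing the highest nonzero digit. The basis consisting of $[0]$ and the $[b]-[b^\flat]$ splits $\sF^{(p)}$ into elementary systems. Negation permutes the tensor products of these bases over the odd primes, and only $[0]$ is fixed. Choosing one element from each free orbit, we write $\sS$ as the sum of $\sS^{(2)}$ and of tensor products of $\sF^{(2)}$ with elementary systems. Both $\sF^{(2)}$ and $\sS^{(2)}$ are towers of surjections of free groups, so they split as well. A section over $\sS^{(2)}$ is given by choosing the sign of $b$ so that its odd part is $1$ modulo $4$. Finally, let $\mathbf e_s$ be the tensor product of the $[p^j]-[p^{j-1}]$, where $j=\ord_ps$, with $[1]$ in place of this factor if $j=0$.
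\end{proof}

We use this section to regard $\sS_m$ as a subgroup of $\sF_m$. Write $m=2^hm'$ with $m'$ odd, and $\Z/m=\Z/2^h\times\Z/m'$. Define $\ev\colon\sF_m\to\Q(\zeta_m)^*/\Q^*$ by $\ev[0]=1$ and
$$\ev[b]=\zeta_m^{-(0,\,y/2)}\,(1-\zeta_m^b)\qquad\text{for }b=(x,y)\neq0.$$
Then $\ev[-b]$ and $\ev[b]$ differ by a root of unity, and they are equal if $2x=0$. Factoring $1-t^b$ into cyclotomic polynomials, we see the following. For $\beta\in\sS_{m^*}$ and a $p$-line through $m^*$, there is a local unit $u$ with
\begin{equation}\label{evloc}
\ev(\beta|_m)\doteq u(\zeta_m)\prod_s\Phi_s^*(\zeta_m)^{\val_s\beta},
\end{equation}
where $m$ and $s$ run over the divisors of $m^*$ on the line.

For $k\geq1$, define $\dup_k\colon\sS_{m'}\to\sS_m$ by
$$\dup_k[y]=[(0,y)]+[(2^{k-1},y)]-[(0,2y)].$$
These maps commute with restriction. For odd $s_0$ with $2^ls_0\mid m$, we have
\begin{equation}\label{valdup}
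\val_{2^ls_0}\dup_k(\mathbf y)=\begin{cases}\val_{s_0}\mathbf y&\text{if }k>l,\\0&\text{if }k\leq l.\end{cases}
\end{equation}
A {\it duplication relation} in $\sS_m$ is an element of the image of $\dup_{\hgt(m)}$, and for odd $m$ only zero is allowed. The duplication relations are killed by $\ev$. They form a direct summand, since $\mathbf y$ can be read off from the symbols whose order is twice an odd number.

Let $q\in\Q$ have denominator $u\mid d$, and let $t$ act on the line $\C_q$ by $\exp(2\pi iq)$. Define $\theta_q(\Lambda_e)\in\sS_m$ to be zero unless $m\mid\lcm(e,u)$. In that case, define it to be $[b]$, where $t^b\in\langle t^e\rangle$ rotates $\C_q$ by the least possible angle in $(0,2\pi]$. Extend $\theta_q$ linearly, and set
$$\theta(J,m)=\sum_{i\in J}\theta_{q_i}(X(J)),\qquad\theta(e,m)=\theta(I_e,m).$$
The function $\theta(e,m)$ is additive.

For a set $\mathcal P$ of primes dividing $m$, let $J^{\mathcal P}$ consist of those $i\in J$ with $\ord_pu_i<\ord_pm$ for all $p\in\mathcal P$. For any function $\phi$ on admissible sets, put
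\begin{equation}\label{alt}
\phi(J,m)=\sum_{\mathcal P}(-1)^{|\mathcal P|}\phi(J^{\mathcal P}).
\end{equation}
By M\"obius inversion, $\phi(I_e,m)$ is additive. In the definition of $\theta_q(\Lambda_e)$, a divisor $s$ of $m$ divides $b$ if and only if it divides $e$. Hence
\begin{equation}\label{Theta}
\val_s\theta(J,m)=\Theta_s(J,m),\qquad\text{where }\Theta_s(J)=|J|\,\chi(J,s).
\end{equation}

\begin{prop}\label{even}
For a null pair, $\theta(e,m)$ is congruent modulo $2\sS_m$ to a duplication relation.
\end{prop}

\begin{proof}
We prove this for all admissible $J$ with $\chi(J,m)=0$, by induction on $|J|$. The coefficient of $[0]$ in $\theta(J,m)$ vanishes by \eqref{Theta}, and so does its coefficient in any duplication relation. We therefore ignore multiples of $[0]$. If $m\nmid|G_J|$, then $\theta(J,m)=0$. Otherwise, by Theorem \ref{structure}, it suffices to treat $\sum_A(-1)^{|A|}\theta(J[A],m)$. This sum equals
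\begin{equation}\label{sum}
\sum_{i\in J}\theta_{q_i}(\Pi)+\sum_{y}(\theta_{q_y}+\theta_{q_z})(\Pi_y),
\end{equation}
where $y$ runs over the open blocks, $z$ is its partner, and
$$\Pi=\sum_A(-1)^{|A|}X(J[A]),\qquad \Pi_y=-\sum_{A\ni y}(-1)^{|A|}X(J[A]).$$
These classes are integral. By \eqref{pair}, $\Pi$ is the product of the $\Lambda_{u_B}-\Lambda_{\bar u_B}$, $B\in\sB$, and of a rational class involving only variables outside the blocks. The same holds for $\Pi_y$, with the factor of $y$ omitted.

The symbol $\theta_q(\Lambda_e)$ does not change if the orbit is divided by a subgroup of $\ker\psi$ acting trivially on $\C_q$. It also does not change if $q$ is replaced by $|K|q$, where $K\subset\ker\psi$ acts trivially on the orbit and faithfully on $\C_q$. So in \eqref{sum} we may replace $u_B$ by $u_B/|K_B|$, and $q_i$ by $|K_B|q_i$ for $i\in B$. In case (I) this turns $\Pi$ into $0$ and $q_y$ into $-q_z$ modulo $\Z$, so \eqref{sum} is even.

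In case (II) we now have $u_B=2\bar u_B$ and $2q_y\equiv-q_z$. Let $e$ denote integers of height $k-1$. If $|\sB|$ is even, then $\Pi$ is a combination of classes $\Lambda_e$, and $\Pi_y$ is a combination of classes $\Lambda_{2e}-\Lambda_e$. If $|\sB|$ is odd, the roles are reversed. In view of the height of $m$, we get $\theta_{q_i}(\Pi)=0$ for $i$ outside the blocks. For $i\in B$, all $e$ occurring in $\Pi$ are multiples of $\bar u_B$. So $\theta_{q_i}(\Pi)$ involves only $[0]$ and the duplication relation $[m/2]$.

For the terms of $\Pi_y$, let $\theta_{q_z}(\Lambda_{2e})=[b]$; here $b$ has odd order. If this symbol is zero instead, so are all the symbols below. For odd $|\sB|$, we find $(\theta_{q_y}+\theta_{q_z})(\Lambda_e)=[-b]+[b]$. For even $|\sB|$, we find
$$(\theta_{q_y}+\theta_{q_z})(\Lambda_{2e}-\Lambda_e)=[-2b]+[b]-[-b+m/2],$$
which is $2[b]$ minus a duplication relation.
\end{proof}

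For a null pair, write $\theta(e,m)\equiv\dup_{\hgt(m)}\mathbf y(e,m)$ with $\mathbf y(e,m)\in\sS_{m'}/2$, and let $\mathbf y(e,m)=0$ for odd $m$. Along the edges of odd primes, $\mathbf y$ satisfies \eqref{add}. Along an edge of the prime $2$, the relation $\dup_{\hgt(m^*)}[y]$ restricts to $2[y]-[2y]$. So if all three pairs are null, \eqref{add} for $\theta$ gives
\begin{equation}\label{two}
\mathbf y(e,m)=\mathbf y(e^-,m),\qquad\mathbf y(e,m^*)=0 .
\end{equation}
A {\it half} of a null pair is an element $\beta\in\sS_m$ such that $\theta(e,m)-2\beta$ is a duplication relation. Halves exist by Proposition \ref{even}, and $\ev(\beta)$ does not depend on the choice.

The next statement is an equivariant form of Milnor's duality for torsion \cite{Mi2}.

\begin{lm}\label{dual}
For a null pair, $\tau(e,m)\overline{\tau(e,m)}\doteq\ev\theta(e,m)$ up to a root of unity.
\end{lm}

\begin{proof}
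We may assume $m>1$, and we restrict $f$ to $V=\C^{I_e}$. All torsions have coefficients in $\Q(\zeta_m)$ and are taken modulo rational numbers and roots of unity. They are then independent of the smooth equivariant triangulation \cite{Il}.

For $K=\langle t^{e'}\rangle$, let $\tau_K$ be the torsion of the pair $G\times_K(D(V),S(V))$. If $m\mid e'$, we compute it with respect to the fundamental class, and it is rational. Otherwise, stratify $V$ by the set of nonzero coordinates. A stratum with $r$ nonzero coordinates contributes either no chains at all, or the torsion of a nontrivial rank one local system on an $r$-torus, shifted by $r$ degrees. This is trivial for $r\geq2$. For the $i$-th axis it is $\ev\theta_{q_i}(\Lambda_{e'})$. So in all cases $\tau_K=\prod_i\ev\theta_{q_i}(\Lambda_{e'})$.

Extend the triangulation of $Z$ to $S(V)$. The dual blocks of the simplices outside $Z$ form a complex $Z'$, onto which $\{\operatorname{Re}f\leq0\}\cong Z$ collapses equivariantly. So both $Z$ and $Z'$ have torsion $\tau^{-1}$, where $\tau=\tau(e,m)$. Filter $(S(V),Z')$ by the dual blocks of the simplices of $Z$. The resulting chain complex is the conjugate dual of that of $Z$. Its torsion is $\bar\tau^{-1}$, since $S(V)$ has odd dimension and $G$ preserves its orientation. The dual block of an $i$-simplex with stabilizer $K$, multiplied by an $(i+1)$-disc with trivial action, is equivariantly PL homeomorphic to $D(V)$. So its orbit contributes the factor $\tau_K^{(-1)^{i+1}}$. The torsion of $S(V)$ is $\tau_G^{-1}$. By multiplicativity,
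$$\tau\bar\tau=\tau_G\prod\tau_K^{(-1)^{i+1}},$$
with one factor for each orbit of simplices of $Z$. The right side is $\ev\theta(e,m)$, because $X(I_e)$ is $1$ minus the equivariant Euler characteristic of $Z$.
\end{proof}

\begin{prop}\label{torsion}
There is an additive function $\rho(e,m)\in\langle-1,\zeta_m\rangle/\{\pm1\}$ such that $\tau(e,m)\doteq\rho(e,m)\ev(\beta)$ for every null pair $(e,m)$ and every half $\beta$ of it.
\end{prop}

\begin{proof}
For null pairs, set $\rho=\tau/\ev(\beta)$. Fix a null pair $(e,m^*)$ and a prime $p$, and let $s$ be a proper divisor of $m^*$ on its $p$-line. Then $\chi(e,s)=\chi(e^-,s)$. If this number is nonzero, its sign shows that $n_e\equiv n_{e^-}\bmod2$. So \eqref{Theta} gives
$$\val_s\theta(e,m^*)=2(r_e-r_{e^-})\chi(e^-,s).$$
There is a half $\beta^*$ with $\val_s\beta^*=(r_e-r_{e^-})\chi(e^-,s)$ for all such $s$, and with $\val_{m^*}\beta^*=0$. Indeed, by \eqref{valdup} any half will do for odd $p$, and for $p=2$ it suffices to add a multiple of $[m^*/2]$. Comparing \eqref{loc} with \eqref{evloc}, we see that $\rho(e,m^*)$ is a rational number times a unit at $p$. As $p$ is arbitrary, it is a rational number times a unit of $\Z[\zeta_{m^*}]$. By Lemma \ref{dual}, all conjugates of this unit have the same absolute value. So it is a root of unity, by Kronecker's theorem.

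Now let $m\mid m^*$ be an edge of the prime $p$ with $(e,m)$ also null. If $p=2$, take $\beta^*=\theta(e,m^*)/2$, as \eqref{two} permits. Then the sum of $\beta^*|_m$ and a half of $(e^-,m)$ is a half of $(e,m)$. So \eqref{loc} and \eqref{evloc} provide a single local unit $u$ with
$$\rho(e,m^*)\doteq u(\zeta_{m^*}),\qquad\rho(e,m)/\rho(e^-,m)\doteq u(\zeta_m).$$
Write $\rho(e,m^*)\doteq\zeta_{m^*}^a$. Then $t^{-a}u$ is congruent to a rational number modulo $\Phi_{m^*}$, and $\Phi_{m^*}(\zeta_m)\in p\Z[\zeta_m]$. So the root of unity $\varepsilon=\rho(e,m)\rho(e^-,m)^{-1}\zeta_m^{-a}$ is congruent to a rational number modulo $p$. Since $\Z[\varepsilon]$ is the ring of integers of $\Q(\varepsilon)$, this forces $\varepsilon=\pm1$. Thus $\rho$ satisfies \eqref{add}, and Lemma \ref{ext} applies.
\end{proof}

\section{The prime two}\label{sec5}

Fix $c\geq1$, and regard $T=T_c$ as a graph. Each edge $m\mid m^*$ of $T$ gives a null pair $(d^-,m)$, and the {\it height of the edge} is $\hgt(m)$. For $s\mid d$, let $T(s)$ be the subgraph on the multiples of $s$. An {\it end of $s$} is a vertex $m\in T(s)$ such that $m/s$ is $1$ or a prime power. If $m\neq s$, we attach to it the set $J_m=I_{d^-}$ determined by the edge $s\mid m$. The number
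\begin{equation}\label{ends}
\chi_s:=\chi(J_m,s)=(-1)^n(\nu(s)-c)
\end{equation}
is the same for all ends of $s$. If $s\notin T$, it is nonzero, and its sign determines the parity of $|J_m|$. So this parity is also the same for all ends of $s$.

\begin{prop}\label{round}
For each odd $s_0\mid d$, there are functions $F_k\colon T(s_0)\to\Z$, $k\geq1$, almost all zero, with the following properties.
\begin{enumerate}[(1)]
\item $F_k$ is constant along the edges of height $\neq k$. Along an edge $m\mid m^*$ of height $k$, it changes by an integer congruent to $\val_{s_0}\theta(d^-,m)$ modulo $2$.
\item For $s=2^ls_0$, the sum $\sum_{k>l}F_k$ takes the same value at any two ends of $s$ in the same connected component of $T(s)$.
\end{enumerate}
\end{prop}

We build $F_k$ from invariants with values in $\F_2$. For admissible $J$, let $J^o$ be the set of its variables of height zero. Set $\epsilon=|J|$, $\epsilon_0=|J^o|$ and $\chi_0=\chi(J^o,s_0)$, all modulo $2$. For $i\in J\setminus J^o$, let
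$$c_i=\chi\big(X(J^o)\Lambda_{u_i},s_0\big)\in\F_2,\qquad\bc_i=(c_i,1+c_i)\in\F_2^2 .$$
Note that $c_i$ depends only on $J^o$ and the odd part of $u_i$. For $j\geq1$, set
$$\bv_j=(A_j,B_j)=\sum_{\hgt(u_i)\geq j}\bc_i,\qquad N_j=A_jB_j,\qquad\delta_j=\bv_j+\bv_{j+1}.$$
If $u_i$ is even, then $v_i$ is odd, and $\Lambda_{u_i}\Lambda_{u_j}$ is even for any other even $u_j$. Therefore, modulo $2$,
\begin{equation}\label{mod2}
\chi(J,s_0)=\chi_0+A_1,\qquad\chi(J,2^ls_0)=A_l\quad(l\geq1).
\end{equation}
Let $\alpha=\nu(4s_0)-c\in\F_2$, and let $\epsilon_1$ be the parity of the number of variables of height $\leq1$. Define
$$w_1=\Theta_{s_0}+N_2,\qquad w_k=N_k+N_{k+1},\qquad\gamma_k=\alpha\epsilon_1+\#\{j:2\leq j<k,\ \delta_j\neq0\}\qquad(k\geq2).$$
Thus $\sum_kw_k=\Theta_{s_0}$, and $\gamma_k$ is a function of $\epsilon_0,\delta_1,\dots,\delta_{k-1}$.

\begin{lm}\label{inv}
Let $J$ be admissible, with $s_0\mid m$ and $\chi(J,m)=0$. Then $\phi(J,m)=0$, in the notation \eqref{alt}, for the following functions $\phi$.
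\begin{enumerate}[(1)]
\item $w_k$ and $w_k\gamma_k$, if $k\geq2$ and $k\neq\hgt(m)$.
\item $w_1$, if $\hgt(m)\neq1$.
\item For $2\leq l\leq\hgt(m)$, the functions
$$gA,\qquad gaA,\qquad g\,(bA+w_l),\qquad a\,(bA+w_l),\qquad b\,(aB+w_l),$$
where $(A,B)=\bv_l$, $(a,b)=\delta_{l-1}$, and $g$ is any function of $\epsilon_0,\delta_1,\dots,\delta_{l-2}$.
\end{enumerate}
\end{lm}

\begin{proof}
For odd $m$, (2) follows from (1) and Proposition \ref{even}, so in (2) we assume $\hgt(m)\geq2$. If $m\nmid|G_J|$, the terms of \eqref{alt} cancel in pairs. Otherwise we apply Theorem \ref{structure}, writing $\mathcal A$ for sets of open blocks and $h$ for the integer $k$ of case (II). By induction, it suffices to show that $\sum_{\mathcal A}\phi(J[\mathcal A],m)=0$.

If some partner is missing from $J^{\mathcal P}$, then so is its block, and the terms with this $\mathcal P$ cancel. Otherwise, \eqref{private} shows that $J^{\mathcal P}$ contains all blocks, with one exception: in case (II) with $|\sB|$ even, adding $2$ to $\mathcal P$ deletes exactly the blocks. So we fix a set $J'=J^{\mathcal P}$ containing all blocks and partners. We must show that the sum of $\phi$ over the sets $J'[\mathcal A]$ is zero, where in the exceptional situation we also include the {\it lower} sets $J'[\mathcal A]\setminus\bigcup\sB$.

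Division by the odd part of $K_B$ does not affect multiplicities of characters of order $s_0$. Together with \eqref{pair}, this has two consequences. First, $\bc_y=\bc_z$ for an open block whose partner has positive height. Second, suppose that $u_B$ is odd. If $B$ is open, deleting it with its partner changes none of the invariants. If $B$ is closed, then $\chi_0$ and all $c_i$ vanish, and so do all our functions. This settles case (I) for odd $u_B$, and also when $y$ and $z$ have the same positive height.

In the rest of case (I), $|K_B|$ is even. If $\bar u_B$ is odd, then by \eqref{private} $m$ is odd and only $B$ has positive height. So all $N_j$ vanish, which gives (1). If $\bar u_B$ is even, then $y$ is the only variable higher than $z$, and $\hgt(u_z)\geq\hgt(m)$. Deleting $y$ and $z$ does not change $\bv_j$ for $j\leq\hgt(u_z)$, and $N_j=0$ for larger $j$ before and after. So none of our functions changes.

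Consider case (II). We have $N_j=0$ for $j>h$ on all our sets. This settles the case $h=1$. For $h\geq2$, all blocks are open and $J^o$ is the same for all our sets. Let $\bv=\sum_{y\notin\mathcal A}\bc_y$. On $J'[\mathcal A]$, we have $\bv_h=\bv$, and $\bv_j$ is independent of $\mathcal A$ for $j<h$. On the lower set, $\bv$ is added to each of $\bv_1,\dots,\bv_h$. So each term depends on $\mathcal A$ only through $\bv$. Each value of $\bv$ is taken an even number of times, unless $|\sB|=2$ and $\bv$ runs once through $\F_2^2$. Assume that this is the case, so that $h=\hgt(m)$.

The sum over $\F_2^2$ of an affine function is $0$, and the sum of the product of the two coordinates is $1$. So, over our eight sets, each of $N_1,\dots,N_h$ has sum $1$. By \eqref{mod2}, the same is true of $\Theta_{s_0}=(\epsilon_0+A_1+B_1)(\chi_0+A_1)$. Moreover, $\epsilon_0,\delta_1,\dots,\delta_{h-2}$ are constant. This proves (1), (2), and (3) for $l<h$. For $l=h$, the functions in (3) vanish on the lower sets. On the other four sets we have $w_l=AB$, while $a_0=a+A$ and $b_0=b+B$ are constant. The functions become
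$$gA,\qquad g(a_0+1)A,\qquad gb_0A,\qquad(a_0+1)b_0A,\qquad(b_0+1)a_0B,$$
and each of these has sum zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{round}]
For $m\in T(s_0)$, set $\phi\{m\}=\phi(I)-\phi(I,m)$. Along an edge, this changes by $\phi(I_{d^-},m)$. For $k\geq2$, define
$$F_k(m)=\begin{cases}0&\text{if }w_k\{m\}=0,\\(-1)^{(w_k\gamma_k)\{m\}}&\text{if }w_k\{m\}=1.\end{cases}$$
Let $\epsilon_*$ be $1$ if $\chi_{s_0}<0$, and $0$ otherwise. Define $F_1(m)$ to be $0$ if $w_1\{m\}=\epsilon_*\chi_{s_0}$ in $\F_2$, and $-(-1)^{\alpha\epsilon_*}$ otherwise. Property (1) follows from Lemma \ref{inv}(1),(2), since $\sum w_k=\Theta_{s_0}$.

Fix $s=2^ls_0$. The functions $w_k$ and $w_k\gamma_k$ with $k>l$, and those of Lemma \ref{inv}(3), vanish on every $J$ with $s\nmid|G_J|$. For such a function $\phi$ and an end $m$ of $s$, formula \eqref{alt} gives $\phi\{m\}=\phi(J_m)$ if $m\neq s$, and $\phi\{s\}=0$. If $s\in T$, then $\chi(J_m,s)=0$, and Lemma \ref{inv} gives $w_k(J_m)=w_k(J_m,s)=0$ for $k>l$. So the sum in (2) vanishes at all ends.

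Assume now that $s\notin T$, and evaluate all invariants on $J_m$. By \eqref{ends}, $\epsilon$ is the same for all ends. Regard $N_k$ as an integer in $\{0,1\}$. For $k\geq2$ and $k>l$, we claim that
\begin{equation}\label{tele}
F_k(m)=(-1)^{\gamma_k}N_k-(-1)^{\gamma_{k+1}}N_{k+1}.
\end{equation}
Indeed, $N_k=N_{k+1}=1$ implies $\delta_k=0$ and $\gamma_{k+1}=\gamma_k$. On the other hand, $N_k\neq N_{k+1}$ implies $\delta_k\neq0$ and $\gamma_{k+1}=\gamma_k+1$.

If $N_2=1$, then $\epsilon_1=\epsilon$. So for $l\leq1$ we get $\sum_{k\geq2}F_k(m)=(-1)^{\alpha\epsilon}N_2$. For $l=0$, this is cancelled by $F_1(m)$. For $l=1$, we must show that $N_2$ is constant on the ends in a component. By Proposition \ref{even}, \eqref{valdup} and Lemma \ref{inv}, the function $\Theta_s+N_2$ vanishes modulo $2$ on the null pairs $(e,m)$ with $s\mid m$. So it is constant on these ends, and so is $\Theta_s\equiv\epsilon\chi_s$.

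Let $l\geq2$. By \eqref{tele}, the sum in (2) is $(-1)^{\gamma_{l+1}}N_{l+1}$. On the ends in one component of $T(s)$, the parity $\epsilon$ and all functions of Lemma \ref{inv}(3) are constant. The sum $\epsilon+a+b+A+B$ is a function of $\epsilon_0,\delta_1,\dots,\delta_{l-2}$. Hence
$$gN_{l+1}=g\,(bA+w_l)+gA\,(b+B)$$
is constant for every $g$. In particular, $N_{l+1}$ is constant, and we may assume that it equals $1$. Then $\epsilon_0,\delta_1,\dots,\delta_{l-2}$ are constant, and
$$w_l=AB+1,\qquad\delta_l=(A+1,B+1).$$
The number $a$ equals $aA$ if $A=1$, and $a(bA+w_l)$ if $A=0$. So $a$ is constant, and therefore $b+B$ is constant as well. It remains to see that $\gamma_{l+1}$ is constant.

If $a=A$, then $b=b(aB+w_l)$ is constant, and so are $\delta_{l-1}$ and $\delta_l$. Let $a\neq A$ and $l\geq3$. Then $\gamma_{l+1}+\gamma_{l-1}$ equals $0$ if $A=0$, and $b+B+1$ if $A=1$. Finally, let $l=2$. Here $A=\alpha$ by \eqref{ends} and \eqref{mod2}. So $\gamma_3$ equals $1$ if $A=0$, and $\epsilon_0+a+b+B+1$ if $A=1$.
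\end{proof}

\section{Gluing the local decompositions}\label{sec6}

\begin{prop}\label{gauge}
There are $\beta_m\in\sS_m$, for $m\in T$, with the following properties.
\begin{enumerate}[(1)]
\item For each edge of $T$, the element $\beta_m-\beta_{m^*}|_m$ is a half of $(d^-,m)$.
\item $\val_m\beta_m=0$, and $\val_s\beta_m=(r_d-\lfloor|J_m|/2\rfloor)\chi_s$ whenever $m\neq s$ is an end of $s$.
\end{enumerate}
\end{prop}

\begin{proof}
For $k\geq1$, consider the function on null pairs which equals $\mathbf y(e,m)$ if $\hgt(m)=k$, and zero otherwise. It satisfies \eqref{add}, by \eqref{two}. So it extends to an additive function, by Lemmas \ref{ext} and \ref{split}. Evaluate the extension at $(d,m)$ for $m\in T$. Lift the result to $\mathbf w_k(m)\in\sS_{m'}$ by choosing the coordinates of Lemma \ref{split} in $\{0,1\}$. Then $\mathbf w_k$ is compatible with restriction along the edges of height $\neq k$. Along an edge of height $k$, it changes by $\mathbf y(d^-,m)$ modulo $2$.

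Next add multiples of the $\mathbf e_{s_0}$, so that $\val_{s_0}\mathbf w_k$ becomes the function $F_k$ belonging to $s_0$, for every odd $s_0$. By Proposition \ref{round}(1) and \eqref{valdup}, this preserves both properties of $\mathbf w_k$.

The family $\theta(d,m)-\sum_k\dup_k\mathbf w_k(m)$ is now compatible modulo $2$ along all edges of $T$. Reducing its coordinates to $\{0,1\}$, we get a family $V_m\in\sS_m$ which is congruent to it modulo $2$ and is exactly compatible. Set
$$\beta_m=\tfrac12\Big(\theta(d,m)-\sum_k\dup_k\mathbf w_k(m)-V_m\Big).$$
Then (1) holds.

Let $m$ be an end of $s=2^ls_0$. By \eqref{Theta}, we have $\val_s\theta(d,m)=(-1)^nnc+(n-|J_m|)\chi_s$, where the last term is zero if $m=s$. Let $\bar n$ and $\bar\epsilon$ be the residues of $n$ and $|J_m|$ in $\{0,1\}$. By \eqref{valdup}, condition (2) is equivalent to
$$\val_sV_m=(-1)^nnc+(\bar n-\bar\epsilon)\chi_s-\sum_{k>l}F_k(m)$$
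for all $s$ and all ends $m$ of $s$. The two sides are congruent modulo $2$. The left side is constant on each component of $T(s)$. The right side is constant on the ends in each component, by \eqref{ends} and Proposition \ref{round}(2). So we obtain equality by adding to $V_m$ an even multiple of $\mathbf e_s|_m$, with a coefficient which is constant on each component of $T(s)$. This preserves the compatibility of $V$ and all other valuations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $c\geq1$ and $m\in T=T_c$, choose a generator
$$\eta_m\doteq\frac{\omega(d,m)}{\rho(d,m)\ev(\beta_m)}.$$
Fix a prime $p$ and a $p$-line meeting $T$, and let $m^*$ be the largest element of $T$ on it. For every other $m\in T$ on the line, the pair $(d^-,m)$ is null. By Propositions \ref{torsion} and \ref{gauge}(1),
$$\tau(d^-,m)\doteq\frac{\rho(d,m)\ev(\beta_m)}{\rho(d,m^*)|_m\,\ev(\beta_{m^*}|_m)} .$$
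Substitute this into \eqref{loc} with $e=d$. By \eqref{evloc} and Proposition \ref{gauge}(2), the product over $s$ in \eqref{loc} agrees with $\ev(\beta_{m^*}|_m)$ up to a local unit. Also, $\rho(d,m^*)|_m$ is the value of a fixed power of $t$. So there is a single local unit $u$ such that
$$\eta_m\doteq u(\zeta_m)\,\xi(d,m)\qquad\text{for all $m\in T$ on the line.}$$
The summands occurring in $\xi(d,m)$ are those of $x_{p,1},\dots,x_{p,c}$, and their polynomials agree with $P_1,\dots,P_c$ up to local units. The units on the various $p$-lines combine to a unit of $\Z_p[G]$. Thus the hypothesis of Lemma \ref{glue} is satisfied by the $\eta_m$ if $n$ is even, and by the $\big(\eta_m\prod_{j\leq c}P_j^*(\zeta_m)\big)^{-1}$ if $n$ is odd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main}, $M\otimes\F_p\cong\bigoplus_c\F_p[t]/(P_c)$. Modulo $p$, we have $\Phi_{p^j}=(t-1)^{\varphi(p^j)}$, and no other cyclotomic polynomial vanishes at $1$.
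\end{proof}

\begin{rmk}
Proposition \ref{local} uses only that each fixed locus has torsion free reduced homology in a single degree, which increases with the locus. So it applies equally to any symmetry of finite order of an isolated hypersurface singularity. The gluing argument depends on quasihomogeneity through Theorem \ref{structure}, and we do not know whether Theorem \ref{main} extends to such symmetries.
\end{rmk}

\end{document}
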